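\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}
\usepackage{enumerate}

\newcommand{\eps}{\varepsilon}
\newcommand{\PHP}{\mathrm{PHP}}
\newcommand{\AC}{\mathrm{AC}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\spl}{\mathrm{split}}
\newcommand{\depth}{\mathrm{depth}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The Pigeonhole Principle in Frege Systems of Sublogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Frege refutation of the pigeonhole formula with $N+1$ pigeons and $N$ holes has $2^{N^{1-o(1)}}$ lines whenever its lines are {\em polynomial-size formulas of depth $o(\log N)$}. The bound and the range of depths are both essentially optimal: $2^{O(N)}$ lines suffice in constant depth, and polynomially many suffice in depth $O(\log N)$. The best previous bound, due to H{\aa}stad \cite{HastadPHP}, was $2^{N^{1/2-o(1)}}$ for depth $o(\frac{\log N}{\log\log N})$. It follows that the least depth of a polynomial-size Frege proof of the pigeonhole principle is $\Theta(\log N)$. We also raise the lower bound on total size in depth $d$ from about $\exp(N^{1/(4d-2)})$ to $\exp(\Omega(N^{1/(2d-1)}))$. The proof has two components.
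\medskip

\textbf{A weighted switching lemma for matchings.}
We give a random restriction of the pigeonhole principle on bounded-degree graphs that switches all but a small {\em weighted fraction} of any family of width-$k$ DNFs. It shrinks the graph by a factor $O(k^2)$, whatever the size of the graph or of the family.
\medskip

\textbf{Evaluation of formulas.}
Rossman and Srinivasan \cite{RS} approximate $\AC^0[\oplus]$ formulas by sharing out the error among subformulas according to their size. Choosing our weights in the same spirit, we evaluate a depth-$d$ line of size $M$ using DNFs of width only $O(1+\frac1d\log M)$.
\end{abstract}

\section{Introduction}

The pigeonhole principle is the standard test of strength for a propositional proof system. Let $\PHP_N$ be the unsatisfiable CNF asserting that there is a bijection between $N+1$ pigeons and $N$ holes. Haken \cite{Haken} showed that its resolution refutations have exponential size. Buss \cite{Buss} showed that it has Frege refutations of polynomial size, and these can be taken to have depth $O(\log N)$ (see \cite[Section 4.4]{Krajicek}). How much depth a short refutation needs has been studied ever since.

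Ajtai \cite{Ajtai} proved that constant depth is not enough. The bound was raised to $\Omega(\log^* N)$ by Bellantoni, Pitassi and Urquhart \cite{BPU}, and to $\Omega(\log\log N)$ by Pitassi, Beame and Impagliazzo \cite{PBI} and Kraj\'{\i}\v{c}ek, Pudl\'ak and Woods \cite{KPW}. There it stayed for thirty years. In the meantime, stronger bounds were found for Tseitin formulas \cite{PRST,HastadTseitin}. Pitassi, Ramakrishnan and Tan \cite{PRT} also proposed measuring the number of lines separately from the size $M$ of each line, and H{\aa}stad and Risse \cite{HR} sharpened their trade-off between the two.

The closest work to ours is that of H{\aa}stad \cite{HastadPHP}, who carried these advances over to the pigeonhole principle on a square grid. For $\PHP_N$ in depth $d$, his results give
\[
  \text{size } \exp\big(\widetilde\Omega(N^{1/(4d-2)})\big)
  \qquad\text{and}\qquad
  \exp\big(\sqrt N/(\log M)^{O(d)}\big) \text{ lines}.
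\]
This leaves two gaps. First, both bounds become trivial at depth $\Theta(\frac{\log N}{\log\log N})$, short of Buss's upper bound. Second, even in constant depth, the bound on the number of lines is far from the upper bound $2^{O(N)}$ \cite{BP}.

The first gap has a counterpart in circuit complexity. An argument that pays a factor $\log M$ for each layer cannot tell a formula from a circuit, and polynomial-size circuits of depth $O(\frac{\log N}{\log\log N})$ can already count. Rossman \cite{Rossman15} for $\AC^0$, and then Rossman and Srinivasan \cite{RS} for $\AC^0[\oplus]$, showed that for {\em formulas} the price of a layer drops to $O(\frac1d\log M)$. The lines of a Frege proof are formulas. We combine this idea with a new random restriction and close both gaps.

\begin{theorem}\label{thm:main}
For every Frege system there are constants $C,\eps>0$ such that the following hold.
\begin{enumerate}[\normalfont(i)]
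\item
If a depth-$d$ refutation of $\PHP_N$ has $L$ lines, each of size at most $M$, then
\[
  \log(2L) \ \ge\ \frac{N}{\big(C(1+\frac1d\log M)\big)^{4d}}.
\]
In particular, $L\ge 2^{N^{1-o(1)}}$ when $M\le\poly(N)$ and $d\le o(\log N)$.
\item
For all $1\le d\le\eps\log N$, every depth-$d$ refutation of $\PHP_N$ has size at least
\[
  \exp\Big(\eps\Big(1+\frac{d^2}{\log N}\Big)N^{1/(2d-1)}\Big).
\]
In particular, polynomial-size refutations have depth $\Omega(\log N)$.
\end{enumerate}
\end{theorem}

By the upper bounds of \cite{Buss,BP}, the exponent $1-o(1)$ and the range $o(\log N)$ in (i), as well as the depth bound in (ii), are best possible. Our formula $\PHP_N$ includes the functionality and onto axioms, so the theorem also holds for the versions that omit them.

\subsection{Proof outline}

\paragraph{Sharing out the error.} The usual strategy \cite{PBI,KPW} applies one random restriction per layer and replaces every gate by a decision tree of depth $k$. Each gate fails to switch with probability $2^{-\Omega(k)}$. If no gate is allowed to fail, then we need $k\approx\log M$. The key idea of \cite{RS} is that a formula does not need this much accuracy everywhere. A subformula of size $s_i$ in a formula of size $s$ is given a share $s_i/s$ of the error, and the costs $\log(s/s_i)$ add up to only $\log M$ along any path.

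In \cite{RS}, errors are removed by taking independent copies of a polynomial. We have only one restriction per round, so a gate that fails is simply tried again in the next round, much as in \cite{Rossman15}. To see the effect, consider a formula in which every gate has fan-in $t$, so that $M\approx t^d$, and let $k$ be a large multiple of $\log t$. A $t^{-2}$ fraction of the gates fail in a round, and a $t^{-2a}$ fraction of the root-to-leaf paths are delayed by $a$ rounds, up to factors $2^{O(d)}$. There are only $t^d$ paths, so $O(d)$ rounds finish the whole formula. For unbalanced formulas we weight each gate by the number of paths that are waiting for it.

\paragraph{A switching lemma with no logarithmic loss.} For polynomial-size lines of depth close to $\log N$, the parameter $k$ is close to a constant. We therefore need a restriction that shrinks the instance by a factor depending on $k$ alone. The restrictions of \cite{PBI,KPW} lose a power of $N$, and those of \cite{HastadPHP} lose a power of $\log N$.

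Like H{\aa}stad \cite{HastadTseitin,HastadPHP}, we keep the live graph of bounded degree and hide each live vertex among many candidates. Our way of hiding is different. We replace every vertex by a {\em cloud}, and choose one random {\em center} in each cloud to stay alive. The other vertices are matched at random so that exactly $T$ pairs run between any two adjacent clouds. Once two centers are matched to each other, their edge cannot be told apart from the $T$ others. This symmetry is exact, so there are no atypical clouds to rule out. Between rounds we split vertices to bring the degree back down. Since we build the graphs ourselves, we can end with an expander instead of a grid. This is what replaces $\sqrt N$ by $N$.

\paragraph{Many lines.} To handle exponentially many lines, we follow \cite{PRT,HR} and give each line its own common decision tree, obtained from a multi-switching lemma \cite{IMP,Hastad14}. The standard multi-switching lemma spends $\log M$ bits to name a DNF that has failed, which would bring back $k\approx\log M$. We only ask that the failing DNFs have small total weight. If their weight is large, then a random DNF is likely to be one of them, and naming it is cheap. For ordinary $\AC^0$ formulas, sharper statements of this kind are known from the work on criticality \cite{Rossman19,HMS}, by different methods.

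\section{Preliminaries}

Logarithms are to base $2$. Formulas are built from {\em atoms} (variables and the constants $0,1$) using $\neg$ and binary $\vee,\wedge$. The size of a formula is its number of symbols, and ``subformula'' always means an occurrence. A {\em gate} is a subformula $A=A_1\circ A_2$ with $\circ\in\{\vee,\wedge\}$. Its {\em controlling value} is $1$ for $\vee$ and $0$ for $\wedge$. Each $A_i$ contributes to the {\em members} of $A$: it contributes its own members if its top connective is $\circ$, and itself otherwise. Atoms have depth $0$, negation does not change depth, and the depth of a gate is one more than the largest depth of a member.

A {\em Frege system} is given by a finite, implicationally complete set of sound rules, applied under substitution. Our lower bounds use only finiteness and soundness. A {\em refutation} of a CNF is a sequence of formulas, called lines, that ends with $0$. Each line is a clause of the CNF or follows from earlier lines by a rule. The size of a refutation is the total size of its lines, and its depth is their largest depth.

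By a {\em graph} we mean a bipartite graph without isolated vertices that has one more pigeon than it has holes. It is {\em sparse} if its maximum degree is at most $6$. For a vertex set $X$, let $E_X$ be the set of edges with an endpoint in $X$, and let $\Gamma_r(X)$ be the set of vertices within distance $r$ of $X$. Let $K_N$ be the complete bipartite graph with $N+1$ pigeons and $N$ holes. The formula $\PHP_N$ has a variable $x_e$ for each edge of $K_N$. For each vertex $v$ it has the clause $\bigvee_{e\ni v}x_e$, and the clauses $\neg x_e\vee\neg x_{e'}$ for distinct $e,e'\ni v$.

An {\em assignment} for a graph is an arbitrary $0/1$ labeling $y$ of its edges. The {\em star} of $v$ is the restriction of $y$ to the edges at $v$, and $v$ is {\em matched} if exactly one of them is $1$. An edge is {\em isolated} in $y$ if it is $1$ and both its endpoints are matched. A {\em cell} $(X,\pi)$ consists of a vertex set $X$ and a labeling $\pi$ of $E_X$. Its {\em size} is $|X|$, and we identify it with the set of assignments extending $\pi$.

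Our decision trees query vertices and receive stars as answers. The assignments that reach a leaf of a depth-$k$ tree, if there are any, form a cell of size at most $k$, which we call a {\em leaf cell}. Over a sparse graph, a depth-$k$ tree has at most $64^k$ leaves.

\begin{definition}
A {\em local map} from $G'$ to $G$ is a function $\varphi$ from assignments for $G'$ to assignments for $G$, together with a vertex $v^*$ of $G'$ for each vertex $v$ of $G$, such that the star of $v$ in $\varphi(y)$ depends only on the star of $v^*$ in $y$, and $v$ is matched in $\varphi(y)$ whenever $v^*$ is matched in $y$.
\end{definition}

Local maps compose. A decision tree over $G$ can be {\em pulled back} to $G'$ by querying $v^*$ in place of $v$. This does not increase its depth, and the leaf reached by $y$ in the new tree determines the leaf reached by $\varphi(y)$ in the old one.

\begin{lemma}\label{lem:local}
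Let $H$ be a graph of maximum degree $\delta$.
\begin{enumerate}[\normalfont(a)]
\item If $H$ has at most $N$ holes, then there is a local map from $H$ to $K_N$.
\item There is a local map from $H$ to a sparse graph $\spl(H)$ with at most $2\delta|V(H)|$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), embed $H$ in $K_N$. Set to $1$ a fixed perfect matching of the remaining vertices, and set all other new edges to $0$.

For (b), replace a vertex $v$ with incident edges $e_1,\dots,e_q$ by a path $v_1,v_1',v_2,\dots,v_{q-1}',v_q$, and attach $e_i$ to $v_i$. This adds $q-1$ vertices to each side, and the new graph has maximum degree at most $3$. The old edges keep their values. If $v$ is matched by $e_i$, then the edges of the path take the unique perfect matching of the path with $v_i$ removed. If $v$ is not matched, they are all $0$. Every vertex $u$ of the path has $u^*=v$.
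\end{proof}

\section{Switching Lemma}\label{sec:switch}

In this section we define the random restriction and prove the weighted switching lemma. Fix $\kappa=10^4$ and $c_1=48\cdot 8^\kappa$. For an edge $uv$ of a sparse graph, the set $\Gamma_4(\{u,v\})$ has at most $1562$ vertices. Hence it has at most $\kappa$ vertices and meets at most $\kappa$ edges.

\begin{definition}\label{def:rho}
Let $G$ be sparse and $T\ge1$. The graph $G[T]$ has a {\em cloud} of $T\deg(u)+1$ vertices for each vertex $u$ of $G$, and a complete bipartite graph between the clouds of $u$ and $v$ for each edge $uv$.

Independently for each $u$, label its cloud by a uniformly random bijection with the set
\[
  \{\ast\}\cup\{(e,i): e\ni u,\ i\in[T]\}.
\]
The vertex labeled $\ast$ is the {\em center} of $u$. For each edge $e=uv$, the edge joining the centers of $u$ and $v$ is the {\em live edge over $e$}, and the $T$ edges joining the two vertices labeled $(e,i)$, for $i\in[T]$, are {\em fixed}. For an assignment $y$ for $G$, let $\rho(y)$ give the value $y_e$ to the live edge over $e$, the value $1$ to the fixed edges, and the value $0$ to all other edges.
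\end{definition}

Each side gains $T|E(G)|$ vertices, so $G[T]$ is again a graph in our sense. The random map $\rho$ is a local map from $G$ to $G[T]$, with $v^*=u$ for every $v$ in the cloud of $u$. Clouds have at most $7T$ vertices and degrees are at most $42T$, so
\begin{equation}\label{eq:size}
  |V(\spl(G[T]))|\le 600\,T^2\,|V(G)|.
\end{equation}

A {\em term} is a matching $t$ in $G[T]$. An assignment {\em satisfies} $t$ if every edge of $t$ is isolated in it. A {\em DNF of width $k$} is an ordered list $D$ of terms with at most $k$ edges each. A decision tree over $G$ {\em represents} $D$ on a cell $\cC$ if it has Boolean leaf labels with the following properties. For each $1$-leaf, some single term of $D$ is satisfied by $\rho(y)$ for all $y\in\cC$ reaching that leaf. For each $y\in\cC$ reaching a $0$-leaf, $\rho(y)$ satisfies no term of $D$.

\begin{theorem}\label{thm:switch}
Let $G$ be sparse, and let $k\ge1$, $\ell\ge j\ge1$ and $T\ge c_1k$ be integers. Let $D_1,\dots,D_q$ be DNFs of width $k$ over $G[T]$, with nonnegative weights summing to $1$. With probability at least $1-4^{-\ell}$ over $\rho$, there is a decision tree over $G$ of depth at most $\kappa\ell$ such that, on each of its leaf cells, the DNFs that are not represented by a tree of depth at most $\kappa j$ have total weight at most $2^{-j}$.
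\end{theorem}

The proof is a decoding argument in the style of Razborov \cite{Razborov95}. The device of completing the restriction by a random assignment appears in Kelley \cite{Kelley}, and that of also querying the surroundings of each live vertex appears in \cite{HastadTseitin,HR}.

\begin{proof}
We show that if the tree does not exist, then a short string of advice lets us guess many live edges. We then show that this is unlikely.

\paragraph{Canonical trees.} Fix $\rho$. The canonical tree of a DNF $D$, started at a cell $(Y,\tau)$, works in {\em stages}. Let $t$ be the first term of $D$ that is satisfied by $\rho(y)$ for some $y\in(Y,\tau)$. If there is none, output $0$. Otherwise every edge of $t$ is fixed or live. Call an edge $uv$ of $G$ {\em fresh} if the live edge over it belongs to $t$ and $\{u,v\}\not\subseteq Y$. If no edge is fresh, then $t$ is satisfied throughout the cell, and we output $1$. Otherwise let $U$ be the set of endpoints of the fresh edges, query all of $\Gamma_2(U)$, and go on to the next stage with the resulting cell. We ignore branches whose answers contradict the current cell. This tree represents $D$ on the starting cell.

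Call an index $i$ {\em hard} for a cell if the canonical tree of $D_i$ started there has a branch with more than $j$ fresh edges in total. If $i$ is not hard, then this tree has depth at most $\kappa j$. Call a cell {\em light} if its hard indices have total weight at most $2^{-j}$.

\paragraph{Witnesses.} For a cell $\cC$ and an integer $f$, say that $(\cC,f)$ is {\em stuck} if no decision tree of depth at most $\kappa(\ell-f)$ divides $\cC$ into light cells. In particular, every pair with $f>\ell$ is stuck. Call $\rho$ {\em bad} if the cell of size $0$ is stuck with $f=0$. It suffices to bound the probability that $\rho$ is bad.

Suppose that $(\cC,f)$ is stuck and $f\le\ell$. Then $\cC$ is not light. Given a hard index, choose a branch of its canonical tree with $f'>j$ fresh edges, and let $U$ be the set of their endpoints. Querying $\Gamma_4(U)$ takes at most $\kappa f'$ queries. Hence one of the resulting subcells $\cC'$ of $\cC$ has $(\cC',f+f')$ stuck. We call the passage from $\cC$ to $\cC'$ a {\em phase}. All choices in it are made by some fixed rule.

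Let $I=(i_1,i_2,\dots)$ be indices drawn independently according to the weights, and independently of $\rho$. For bad $\rho$, start from the cell of size $0$ and run phases, using index $i_a$ in phase $a$. Give up if $i_a$ is not hard for the current cell. Stop as soon as the total number $f$ of fresh edges exceeds $\ell$, and in that case say that $(\rho,I)$ has a {\em witness of length $f$}. There are at most $\ell/j+1\le2\ell/j$ phases, and each index is hard with conditional probability more than $2^{-j}$. Therefore
\begin{equation}\label{eq:witness}
  \Pr_{\rho,I}[\text{there is a witness}]\ \ge\ 4^{-\ell}\Pr_\rho[\rho\text{ is bad}].
\end{equation}

\paragraph{Replaying a witness.} Fix a witness of length $f$. Suppose that phase $a$ goes from $(X_{a-1},\pi_{a-1})$ to $(X_a,\pi_a)$. Let $U^a$ be the set of endpoints of its fresh edges, and let $(X_a',\pi_a')$ be the cell at the end of its chosen branch. Thus
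\[
  X_a'=X_{a-1}\cup\Gamma_2(U^a),\qquad X_a=X_{a-1}\cup\Gamma_4(U^a).
\]
Both $\pi_a'$ and $\pi_a$ extend $\pi_{a-1}$, but they need not agree with each other. Write $(X,\pi)$ for the final cell. Then $|E_X|\le\kappa f$.

Number the stages that have fresh edges consecutively, across all phases. Suppose that stage $s$ lies in phase $a$, starts at the cell $(Y_s,\tau_s)$, and finds the term $t_s$. Let $U_s$ be the set of endpoints of its fresh edges. Choose $y^s\in(Y_s,\tau_s)$ such that $\rho(y^s)$ satisfies $t_s$. Define two kinds of {\em flips}:
\begin{align*}
  \delta_s&=\{e\in E_{U_s}: y^s_e\ne\pi_a'(e)\}, &&\text{performed after stage $s$},\\
  \delta_a'&=\{e\in E_{X_a'}:\pi_a'(e)\ne\pi_a(e)\}, &&\text{performed at the end of phase $a$}.
\end{align*}
Note that $\delta_s$ is disjoint from $E_{Y_s}$. Also, $\delta_a'$ is disjoint from $E_{X_{a-1}}$, and so is contained in $E_{\Gamma_2(U^a)}$. We view these sets as vectors modulo $2$, and put $\sigma=\pi+\sum_s\delta_s+\sum_a\delta_a'$.

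Let $y$ be any assignment in $(X,\sigma)$, and let $y_s$ be the result of applying to $y$ all flips performed before stage $s$. We claim the following.
\begin{enumerate}[(1)]
\item The first term of $D_{i_a}$ satisfied by $\rho(y_s)$ is $t_s$.
\item The set $U_s$ is disjoint from $Z_s:=\bigcup_{s'<s}\Gamma_1(U_{s'})\cup\bigcup_{a'<a}\Gamma_3(U^{a'})$.
\item Every fresh edge of stage $s$ is isolated in $y$.
\end{enumerate}

For (1), the flips of later phases avoid $E_{X_a}$, and $\pi_a+\delta_a'=\pi_a'$ on $E_{X_a'}$. So on $E_{X_a'}$ we have $y_s=\pi_a'+\sum_{s'}\delta_{s'}$, where the sum is over the stages $s'\ge s$ of phase $a$. All these flips avoid $E_{Y_s}$, and those with $s'>s$ also avoid $E_{U_s}$. Hence $y_s$ agrees with $y^s$ on $E_{Y_s\cup U_s}$. Every live edge of $t_s$ lies over an edge with both endpoints in $Y_s\cup U_s$, so $\rho(y_s)$ satisfies $t_s$. It satisfies no earlier term, because $y_s\in(Y_s,\tau_s)$.

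For (2), observe that $\Gamma_1(Z_s)\subseteq Y_s$. A fresh edge has an endpoint outside $Y_s$, so neither of its endpoints lies in $Z_s$.

For (3), every edge flipped before stage $s$ has both endpoints in $Z_s$. By (2), the assignments $y$, $y_s$ and $y^s$ therefore agree on $E_{U_s}$. The fresh edges are isolated in $y^s$, and hence in $y$.

\paragraph{The decoder.} The decoder is given $I$, an assignment $y$ for $G$, and $z=\rho(y)$. It is not given $\rho$, but it may {\em inspect} a vertex of $G$ to learn its center. It also receives {\em advice of length $f$}, consisting of $f$ records. Each record has a position in $[k]$, a marker with three values (continue, end of stage, end of phase), and two $\kappa$-bit strings. There are $(3k\cdot4^\kappa)^f$ possibilities for the advice.

In each stage of its phase $a$, the decoder finds the first term of $D_{i_a}$ satisfied by its current assignment, which is initially $z$. The records of the stage point to edges of this term. Each such edge joins the clouds of some edge $uv$ of $G$. For each one in turn, the decoder rejects unless $uv$ is isolated in $y$ and neither $u$ nor $v$ has been inspected. It then inspects $u$ and $v$ and {\em tests} whether the indicated edge is live, rejecting if it is not.

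After all tests of the stage, it inspects $\Gamma_1(U)$, where $U$ is the set of endpoints just tested. It flips the live edges over a subset of $E_U$, which is described by the first strings of the records. At the end of a phase it inspects $\Gamma_3(U')$, where $U'$ is the set of endpoints tested during the phase. It flips the live edges over a subset of $E_{\Gamma_2(U')}$, which is described by the second strings. In both cases it has inspected every center that it needs. It rejects whenever a step is undefined, and accepts if it passes all $f$ tests.

Suppose that $(\rho,I)$ has a witness of length $f$ and that $y\in(X,\sigma)$. Let the advice list the fresh edges and the flips of the witness. By induction, at the start of stage $s$ the decoder holds $\rho(y_s)$ and has inspected exactly $Z_s$. It finds $t_s$ by (1). The fresh edges of a stage are vertex-disjoint, so by (2) and (3) it passes every test. Thus it accepts.

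\paragraph{Counting.} Now fix $I$, $y$ and the advice, and let $\rho$ be random. For each edge $e=uv$ that is isolated in $y$, take a uniformly random permutation of the $T+1$ labels $\ast,(e,1),\dots,(e,T)$, and apply it in the clouds of both $u$ and $v$. Isolated edges are vertex-disjoint, so these permutations act on different clouds. They preserve the distribution of the labeling, and they do not change $z$.

Condition on the labeling before the permutations are applied. Then $z$ is fixed, as are the centers of all vertices that are not on an isolated edge. The live edges over the isolated edges are independent, and each is uniform among $T+1$ possibilities. Every test concerns an isolated edge whose endpoints have not been inspected. It therefore passes with probability at most $1/T$, given everything the decoder has seen. So the decoder accepts with probability at most $T^{-f}$.

Finally, let $y$ be uniform and independent of $(\rho,I)$. Given a witness of length $f$, we have $y\in(X,\sigma)$ with probability at least $2^{-\kappa f}$. A union bound over the advice gives
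\[
  2^{-\kappa f}\Pr_{\rho,I}[\text{there is a witness of length }f]\ \le\ \Big(\frac{3k\cdot4^\kappa}{T}\Big)^f.
\]
As $T\ge48\cdot8^\kappa k$, a witness of length $f$ has probability at most $16^{-f}$. The sum of these bounds over $f>\ell$ is at most $16^{-\ell}$. By (\ref{eq:witness}), $\rho$ is bad with probability at most $4^{-\ell}$.
\end{proof}

\section{Evaluation of Formulas}\label{sec:eval}

In this section we show that $O(d)$ rounds of restriction evaluate every line of a proof, using trees of depth $O(1+\frac1d\log M)$ below a common tree. The following is a variant of the $k$-evaluations of \cite{KPW}, taken one line at a time as in \cite{PRT}.

\begin{definition}\label{def:eval}
Fix a local map $\varphi$ from $G$ to $K_N$, a cell $\cC$ of $G$, and a formula $F$ in the variables of $\PHP_N$. A {\em partial $k$-evaluation} of $F$ on $\cC$ declares some subformulas to be {\em resolved}. It gives each resolved $A$ a decision tree $\cT_A$ of depth at most $k$, computing a Boolean function $g_A$, subject to the following conditions.
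\begin{enumerate}[\normalfont(E1)]
\item Every atom $A$ is resolved, and $g_A(y)$ is its value under $\varphi(y)$.
\item $\neg A$ is resolved if and only if $A$ is, and then $\cT_{\neg A}$ is $\cT_A$ with its leaf labels negated.
\item If a gate $A$ with controlling value $b$ is resolved, then so are its members. Moreover:
\begin{enumerate}[\normalfont(a)]
\item for each $b$-leaf of $\cT_A$ there is a member $B$ such that $g_B(y)=b$ for all $y\in\cC$ reaching that leaf;
\item for each member $B$ and each $b$-leaf of $\cT_B$ there is a set $W$ of at most $7k$ vertices such that $g_A(y)=b$ for all $y\in\cC$ that reach that leaf and match every vertex of $W$.
\end{enumerate}
\end{enumerate}
It is a {\em $k$-evaluation} if all subformulas are resolved.
\end{definition}

These conditions remain true on any subcell of $\cC$. More generally, let $\psi$ be a local map to $G$ that sends a cell $\cC'$ into $\cC$. Pulling back all the trees, and replacing each $W$ by $\{v^*:v\in W\}$, gives a partial $k$-evaluation on $\cC'$ with respect to $\varphi\circ\psi$.

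For integers $d,m,M,L\ge1$, we use the parameters
\begin{equation}\label{eq:params}
  j=\Big\lceil\frac{2\log M+d}{m}\Big\rceil+1,\quad k=\kappa j,\quad R=d+m-1,\quad \Delta=(4\kappa)^R\big(j+\lceil\log L\rceil\big).
\end{equation}
Here $R$ is the number of rounds, of which $m-1$ are spare.

\begin{theorem}\label{thm:eval}
There is an absolute constant $c_2$ for which the following holds. Let $G$ be sparse and $N\ge c_2^R\,j^{2R-2}\,|V(G)|$. Given $L$ formulas of size at most $M$ and depth at most $d$ in the variables of $\PHP_N$, there is a local map $\varphi$ from $G$ to $K_N$ such that each formula $F$ has a {\em common tree}: a decision tree over $G$ of depth at most $\Delta$, on every leaf cell of which $F$ has a $k$-evaluation.
\end{theorem}

\begin{proof}
Put $T_1=c_1$ and $T_r=c_1k$ for $2\le r\le R$. Let $G_R=G$ and $G_{r-1}=\spl(G_r[T_r])$. By (\ref{eq:size}), the graph $G_0$ has at most $N$ vertices if we take $c_2=600c_1^2\kappa^2$. Lemma~\ref{lem:local} then gives a local map from $G_0$ to $K_N$.

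After round $r$ we will have a local map from $G_r$ to $K_N$. Each formula will have a decision tree over $G_r$ of depth at most $\Delta_r$, with a partial $k$-evaluation on each leaf cell. We start with $\Delta_0=0$, resolving only the atoms and the negations required by (E2). Their trees have depth at most $1$.

\paragraph{The weights.} Consider one partial evaluation of one formula. A {\em child} of a gate $A$ is a gate obtained from a member of $A$ by removing its outer negations, if any. A gate is {\em ready} if it is unresolved and all its children are resolved. A {\em chain of length $p$} is a sequence of gates $A_0,\dots,A_p$ in which each is a child of the one before. It is {\em open} if $A_p$ is ready. Give a chain of length $p$ the weight $2^{jp}$, and let $\Psi$ be the total weight of the open chains.

A chain is determined by its two ends and has length at most $d-1$. So initially $\Psi\le M^2\,2^{j(d-1)}$. If any gate is unresolved, then some gate is ready, and $\Psi\ge1$. In that case we give each ready gate a weight, namely the fraction of $\Psi$ that comes from the chains ending at it.

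\paragraph{Round $r$.} Pull back all trees from $G_{r-1}$ to $G_r[T_r]$ using Lemma~\ref{lem:local}(b). Put $k'=1$ if $r=1$, and $k'=k$ otherwise. The members of ready gates have trees of depth at most $k'$. Let $A$ be a ready gate with controlling value $b$. Let $D_A$ list all terms $t$ with at most $k'$ edges for which some member $B$ has $g_B=b$ on every assignment satisfying $t$.

For each formula and each leaf cell of its tree, apply Theorem~\ref{thm:switch} to the DNFs $D_A$ of the ready gates (if there are any), with the weights above and with
\[
  \ell_r=\ell_0+3\Delta_{r-1},\qquad\text{where }\ell_0=j+\lceil\log L\rceil.
\]
There are at most $L\cdot64^{\Delta_{r-1}}<4^{\ell_r}$ applications, so some $\rho$ is good for all of them. Fix it and pull everything back to $G_r$. Below each leaf, attach the tree given by Theorem~\ref{thm:switch}. The new depth is at most $\Delta_r:=\Delta_{r-1}+\kappa\ell_r$. Since $\Delta_r+\ell_0\le4\kappa(\Delta_{r-1}+\ell_0)$, we have $\Delta_R\le\Delta$.

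On each new leaf cell, resolve every ready gate $A$ whose DNF is represented by a tree of depth at most $k=\kappa j$. Take that tree as $\cT_A$, writing $b$ at its $1$-leaves and $1-b$ at its $0$-leaves. Then resolve the negations required by (E2).

Condition (E3a) holds by the definition of $D_A$. For (E3b), fix a $b$-leaf of $\cT_B$. It determines a $b$-leaf of the tree of $B$ over $G_r[T_r]$, whose path queries a set $Q$ of at most $k'$ vertices. Let $W$ consist of the vertices of $G_r$ whose clouds meet $Q$, together with their neighbors. Then $|W|\le7k$. Suppose that $y$ lies in the new cell, reaches the leaf, and matches all of $W$. Then every vertex of $Q$ lies on an isolated edge of $\rho(y)$. These edges form a term $t$ that fixes the stars of $Q$, and so forces $g_B=b$. Thus $t$ belongs to $D_A$ and is satisfied by $\rho(y)$, which gives $g_A(y)=b$.

\paragraph{Progress.} Compare the potential $\Psi'$ on a new leaf cell with the potential $\Psi$ on the old cell above it. Let $A$ be the last gate of a chain that is open after the round. There are two cases.

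If $A$ was ready before the round, then it failed to be resolved. By Theorem~\ref{thm:switch}, the chains of this kind have total weight at most $2^{-j}\Psi$. Otherwise, $A$ has a child that was resolved in this round. Appending that child gives a chain that was open before the round and is $2^j$ times as heavy. Distinct chains have distinct extensions, so the chains of this kind also have total weight at most $2^{-j}\Psi$.

Hence $\Psi'\le2^{1-j}\Psi$. After $R$ rounds, on every leaf cell,
\[
  \Psi\ \le\ M^2\,2^{j(d-1)-(j-1)R}\ =\ 2^{\,2\log M+d-1-(j-1)m}\ <\ 1.
\]
So all gates are resolved.
\end{proof}

\section{Lower Bound}\label{sec:lbd}

In this section we apply Theorem~\ref{thm:eval} with an expander as the final graph. The first lemma is the width lower bound for perfect matching principles of Itsykson, Oparin, Slabodkin and Sokolov \cite{IOSS}, which uses the method of \cite{BW}. We prove it in the form that we need, which is that of \cite{AD}.

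\begin{lemma}\label{lem:consistent}
There is a constant $\gamma>0$ such that, for all large $n$, some sparse graph with $n$ holes has a family of cells, called {\em consistent}, with the following properties. Let $\theta=\lfloor\gamma n\rfloor$.
\begin{enumerate}[\normalfont(C1)]
\item The cell of size $0$ is consistent, and so is every cell that contains a consistent cell.
\item If $(X,\pi)$ is consistent and $|X|<\theta$, then for every vertex $v$ it has a consistent subcell of the form $(X\cup\{v\},\pi')$.
\item If $(X,\pi)$ is consistent, then all vertices of $X$ are matched throughout it.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a constant $\beta>0$ such that, for all large $n$, some $6$-regular bipartite graph with $n+1$ vertices on each side has at least $4|S|$ neighbors for every set $S$ of at most $\beta n$ pigeons \cite[Theorem 4.16]{HLW}. Such a set $S$ has at least $2|S|$ {\em unique neighbors}, that is, holes adjacent to exactly one pigeon of $S$. Delete one hole. Each such $S$ still has at least $|S|$ unique neighbors. Since the regular graph had a perfect matching, some matching covers all the remaining holes. Call such a matching {\em full}, and identify it with its indicator assignment.

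For a cell $\cC$, let $\mu(\cC)$ be the least size of a set $S$ of pigeons that is not covered by any one full matching in $\cC$. Call $\cC$ consistent if $\mu(\cC)>\beta n$. By Hall's theorem, any set of at most $\beta n$ pigeons is covered by a matching. Augmenting paths extend it to a full matching that still covers the set. This gives (C1). For (C3), each $v\in X$ is covered by some full matching in the cell, and the star of $v$ is constant on the cell.

We claim that an inconsistent cell $\cC=(X,\pi)$ has $\mu(\cC)\le6|X|$. Let $S$ attain $\mu(\cC)$, and let $h$ be a unique neighbor of $S$, adjacent to $p\in S$. By minimality, some full matching in $\cC$ covers $S\setminus\{p\}$, and it does not cover $p$. It matches $h$ to a pigeon outside $S$. Reassigning $h$ to $p$ gives a full matching that covers $S$, and therefore lies outside $\cC$. So some edge at $h$ belongs to $E_X$. At most $6|X|$ holes have this property, which proves the claim.

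Take $\gamma=\beta/384$. Querying $v$ divides $(X,\pi)$ into at most $64$ subcells, and $\mu(X,\pi)$ is at most the sum of their values of $\mu$. If they were all inconsistent, this sum would be at most $64\cdot6\theta\le\beta n$. This proves (C2).
\end{proof}

To {\em refine} a consistent cell will mean to pass to a consistent subcell by repeated use of (C2). By walking down a decision tree of depth $k$, we can refine a cell so that it lies within one leaf cell, at the cost of adding at most $k$ to its size. The next lemma says that evaluations behave like truth assignments on consistent cells.

\begin{lemma}\label{lem:truth}
Let $\cC$ be a consistent cell of size at most $\theta-(2d+8)k$. Consider $k$-evaluations on $\cC$ of formulas of depth at most $d$, all with respect to the same local map.
\begin{enumerate}[\normalfont(a)]
\item If $A=A_1\circ A_2$ and $g_A,g_{A_1},g_{A_2}$ are constant on $\cC$, then $g_A=g_{A_1}\circ g_{A_2}$ on $\cC$.
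\item Let $g_A$ and $g_A'$ belong to two occurrences of the same formula $A$, in the same evaluation or in different ones. If both are constant on $\cC$, then they are equal on $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be a gate with controlling value $b$, and suppose that $g_A$ is constant on a consistent subcell of $\cC$. We use two facts about this subcell.
\begin{itemize}
\item[($\downarrow$)] If $g_A=b$ and the size is at most $\theta-k$, then after refining by at most $k$ vertices, some member $B$ has $g_B=b$ throughout. To see this, refine to a leaf of $\cT_A$ and use (E3a).
\item[($\uparrow$)] If some member $B$ has $g_B=b$ throughout and the size is at most $\theta-8k$, then $g_A=b$. To see this, refine to a leaf of $\cT_B$, then refine at the set $W$ from (E3b), and use (C3).
\end{itemize}

For (a), suppose that $g_A=b$. By ($\downarrow$), we can refine so that a member $B$ has $g_B=b$. Either $B$ is some $A_i$, or it is a member of some $A_i$ and ($\uparrow$) applies. In both cases $g_{A_i}=b$. Conversely, suppose that $g_{A_i}=b$. Either $A_i$ is a member of $A$, or ($\downarrow$) gives a member of $A_i$, and hence of $A$, with value $b$. Then $g_A=b$ by ($\uparrow$).

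We prove (b) by induction on $A$, for all consistent subcells of size at most $\theta-(2\,\depth(A)+8)k$. Atoms and negations are covered by (E1) and (E2). Let $A$ be a gate, and suppose by symmetry that $g_A=b$. Refine by ($\downarrow$) so that a member $B$ has $g_B=b$, and refine again so that $g_B'$ is constant. This adds at most $2k$ to the size. By induction $g_B'=b$, and then $g_A'=b$ by ($\uparrow$).
\end{proof}

We can now prove the general trade-off, of which both parts of Theorem~\ref{thm:main} are special cases.

\begin{theorem}\label{thm:tradeoff}
For every Frege system there is a constant $c_3\ge1$ such that the following holds. Suppose that $\PHP_N$ has a refutation with $L$ lines, each of size at most $M$ and depth at most $d$. Then for every integer $m\ge1$, with $j$ and $R$ as in {\rm(\ref{eq:params})},
\[
  N\ \le\ c_3^R\,j^{2R-2}\,(j+\log L).
\]
\end{theorem}

\begin{proof}
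Let $c\ge1$ bound the total number of subformulas in the premises and conclusion of any rule. Take the graph $G$ from Lemma~\ref{lem:consistent}, with $n$ as small as possible subject to
\[
  \theta\ \ge\ (c+1)(\Delta+k)+(2d+8)k.
\]
Since $d\le R$, we have $|V(G)|\le2^{O(R)}(j+\log L)$. Suppose that the stated inequality fails for a large enough $c_3$. Then Theorem~\ref{thm:eval} applies to the lines of the refutation, and gives a local map $\varphi$ and their common trees.

Call a line $F$ {\em falsifiable} if it has a $k$-evaluation on some consistent cell of size at most $\Delta+k$, with $g_F=0$ throughout that cell. The last line is falsifiable, by (C1). Let $F$ be the first falsifiable line, and fix such a cell and evaluation.

Suppose that $F$ is a clause of $\PHP_N$, belonging to the vertex $v$. Refine the cell at $v^*$. Now the star of $v$ in $\varphi(y)$ is constant, and $v$ is matched, by (C3). So some literal $B$ of $F$ has $g_B=1$ throughout. Either $F=B$, or $B$ is a member of $F$ and ($\uparrow$) applies. In both cases $g_F=1$, a contradiction.

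Otherwise $F$ follows by a rule from at most $c$ earlier lines. Refine the cell so that it lies in a leaf cell of the common tree of each premise. This provides a $k$-evaluation of each premise. At most $c$ subformulas of these lines and of $F$ correspond to subformulas of the rule. Refine further so that the cell lies in a leaf cell of the tree of each of them. The resulting cell $\cC$ has size at most $(c+1)(\Delta+k)$.

By Lemma~\ref{lem:truth}(b), all occurrences of a variable of the rule receive the same value on $\cC$. By Lemma~\ref{lem:truth}(a), (E1) and (E2), the values of all the other subformulas of the rule follow the truth tables. The rule is sound and $g_F=0$, so some premise $F'$ has $g_{F'}=0$ on $\cC$.

The cell $\cC$ lies in a leaf cell of the common tree of $F'$, and in a leaf cell of $\cT_{F'}$. The intersection of these two cells has size at most $\Delta+k$, and it is consistent by (C1). The evaluation of $F'$ is valid on it, and $g_{F'}=0$ there. So $F'$ is falsifiable, which contradicts the choice of $F$.
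\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), take $m=d$. Then $R=2d-1$ and $j\le3(1+\frac1d\log M)$. Also $j+\log L\le j\log(2L)$. Theorem~\ref{thm:tradeoff} gives $N\le(c_3j)^{4d}\log(2L)$, which is the stated bound with $C=3c_3$. Write $x=(\log N)/d$. If $M\le\poly(N)$ and $x\to\infty$, then the denominator in (i) is $N^{O((\log x)/x)}=N^{o(1)}$.

For (ii), let the refutation have size $S$ and take $M=S$. For any $m$ we have $\log L\le\log S\le mj$, so $j+\log L\le2^Rj$. Theorem~\ref{thm:tradeoff} gives $N\le(2c_3j)^{2R-1}$. Choose $m=\lceil d^2/\log N\rceil$ and put $Q=N^{1/(2d-1)}$. Then
\[
  \frac1{2R-1}\ \ge\ \frac1{2d-1}-\frac{2(m-1)}{d^2}\ \ge\ \frac1{2d-1}-\frac2{\log N},
\]
so $N^{1/(2R-1)}\ge Q/4$. Therefore
\[
  \frac{2\log S}{m}+\frac dm+2\ \ge\ j\ \ge\ \frac{Q}{8c_3}.
\]
With $x=(\log N)/d\ge1/\eps$, we have $d/m\le x$ and $Q\ge2^{x/2}$. If $\eps$ is small enough, then $d/m+2\le Q/(16c_3)$. Hence $\log S\ge mQ/(32c_3)$. Since $m\ge\frac12(1+d^2/\log N)$, this is the stated bound, after decreasing $\eps$ if necessary.

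Finally, the bound implies $\log S\ge\Omega(x^{-2}2^{x/2}\log N)$. So $S\le\poly(N)$ forces $x\le O(1)$, that is, $d\ge\Omega(\log N)$.
\end{proof}

\section{Conclusion}

For polynomial-size lines, the complexity of the pigeonhole principle changes abruptly at logarithmic depth. By Theorem~\ref{thm:main}(i), for any constants $a$ and $\eta>0$ there is an $\eps>0$ such that refutations with lines of size $N^a$ and depth $\eps\log N$ need $2^{N^{1-\eta}}$ lines, for all large $N$. Polynomially many lines suffice once the size is a suitable polynomial and the depth is $O(\log N)$.

For constant $d$, taking $m=1$ in Theorem~\ref{thm:tradeoff} gives the sharper estimate
\[
  \log L\ \ge\ \Omega\big(N/(\log M)^{2d-2}\big)-O(\log M).
\]
We do not know whether the exponent $2d-2$ here, or $2d-1$ in Theorem~\ref{thm:main}(ii), is optimal. The factor $2$ comes from the $T^2$ edges between adjacent clouds, which become vertices when we reduce the degree. Our argument also uses the freedom to embed arbitrary graphs in $K_N$. We have not proved the corresponding bounds for the grid formulas of \cite{HastadPHP}.

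\end{document}
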